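\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Tail}{Tail}
\DeclareMathOperator*{\osc}{osc}

\title{Optimal regularity in the obstacle problem for the fractional $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that solutions of the obstacle problem for $(-\Delta_p)^s$ are $C^{1,\alpha}$ when $2\le p<2/(1-s)$, and that this fails for every larger $p$. Away from critical points we obtain the optimal regularity $C^{1,\sigma}$, with $\sigma=1-p(1-s)/2$, and we show that the free boundary is $C^{1,\alpha}$ near regular points.
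\end{abstract}

\maketitle

\section{Introduction}

An obstacle problem comes with two basic questions: how smoothly the solution leaves the obstacle, and how smooth the boundary of the contact set is. For the fractional Laplacian, solutions are $C^{1,s}$ and the free boundary is $C^{1,\alpha}$ near the points where this exponent is attained \cite{Sil,CSS}. For the $p$-Laplacian, solutions are $C^{1,\alpha}$ \cite{CL}, and the free boundary is understood away from the critical points of the obstacle \cite{FKR}.

We study the operator that is both nonlocal and degenerate,
\[
(-\Delta_p)^su(x)=\mathrm{P.V.}\int_{\R^d}\frac{|u(x)-u(y)|^{p-2}(u(x)-u(y))}{|x-y|^{d+sp}}\dd y,\qquad s\in(0,1),\quad p\ge2,
\]
and its obstacle problem
\begin{equation}\label{eq:main}
\min\{(-\Delta_p)^su,\ u-\varphi\}=0\quad\text{in }B_2 .
\end{equation}
We write $\Omega=\{x\in B_2:u(x)>\varphi(x)\}$ and call $\p\Omega\cap B_2$ the free boundary. Throughout the paper,
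\[
\sigma:=1-\frac{p(1-s)}2 .
\]
The linearization of $(-\Delta_p)^s$ at a nonconstant affine function has order $2\sigma$. Note that $\sigma>0$ exactly when $p<2/(1-s)$, and that $\sigma=s$ when $p=2$. Weak solutions and the quantity $\Tail(u)$ are defined in Section \ref{s:prelim}.

\begin{theorem}\label{t:C1a}
Let $2\le p<2/(1-s)$ and $\varphi\in C^{1,\beta}(B_2)$ with $\beta\in(0,1]$. Every weak solution of \eqref{eq:main} satisfies
\[
\|u\|_{C^{1,\alpha}(B_1)}\le C\left(\|u\|_{L^\infty(B_2)}+\Tail(u)+\|\varphi\|_{C^{1,\beta}(B_2)}\right),
\]
where $\alpha>0$ and $C$ depend only on $d$, $s$, $p$ and $\beta$.
\end{theorem}

In particular $\nabla u=\nabla\varphi$ on the contact set. Where this vector is not zero we find the exact regularity.

\begin{theorem}\label{t:main}
Let $2\le p<2/(1-s)$, let $\varphi\in C^3(B_2)$, and let $u$ be a weak solution of \eqref{eq:main}. Then $u$ is $C^{1,\sigma}$ in a neighborhood of every point of $B_2$ where $\nabla u\ne0$. At a free boundary point $x_0$ with $\nabla\varphi(x_0)\neq0$, exactly one of the following holds.
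\begin{enumerate}
\item[(i)] Near $x_0$, the set $\Omega$ is the epigraph of a $C^{1,\alpha}$ function for some $\alpha>0$, and there are $c,C>0$ such that
\[
c\,\dist(x,\Omega^c)^{1+\sigma}\le u(x)-\varphi(x)\le C\dist(x,\Omega^c)^{1+\sigma}.
\]
\item[(ii)] $u(x)-\varphi(x)=O(|x-x_0|^{1+\gamma})$ for every $\gamma<\min\{1,2\sigma\}$.
\end{enumerate}
\end{theorem}

Points of type (i) are called regular. Neither the exponent $\sigma$ nor the upper bound on $p$ can be improved.

\begin{theorem}\label{t:sharp}
For all $d\ge1$, $s\in(0,1)$ and $p\ge2$ there is a bounded Lipschitz solution of \eqref{eq:main}, with a nonconstant affine obstacle, that has the following property. If $p<2/(1-s)$, the origin is a regular free boundary point. If $p\ge2/(1-s)$, then $u$ is not $C^{1,\alpha}$ near the origin for any $\alpha>0$.
\end{theorem}

We do not treat $p<2$, and we do not determine the best exponent at critical points of $u$.

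\subsection{Previous results}

The obstacle problem for the fractional Laplacian was analyzed by Silvestre \cite{Sil} and by Caffarelli, Salsa and Silvestre \cite{CSS}. Caffarelli, Ros-Oton and Serra \cite{CRS} found an approach that needs no monotonicity formula, and established a dichotomy like the one in Theorem \ref{t:main} for stable operators. The optimal $C^{1,s}$ estimate for these operators is due to Figalli, Ros-Oton and Serra \cite{FRS}. Ros-Oton and Weidner \cite{RW} extended the theory to kernels that may vanish in some directions. In all these works the order of the operator is fixed and its ellipticity does not depend on the solution.

For the local $p$-Laplacian, we mention the gradient estimates of Choe and Lewis \cite{CL}, the optimal growth at the free boundary proved by Andersson, Lindgren and Shahgholian \cite{ALS}, and the free boundary results of Figalli, Krummel and Ros-Oton \cite{FKR}.

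The study of \eqref{eq:main} for $p\neq2$ begins with Korvenp\"a\"a, Kuusi and Palatucci \cite{KKP}, who proved existence, uniqueness and H\"older continuity. For a long time, differentiability was unknown even without an obstacle. After the Lipschitz estimates of Biswas and Topp \cite{BT} and Biswas and Sen \cite{BS}, Giovagnoli, Jesus and Silvestre \cite{GJS} proved that fractional $p$-harmonic functions are $C^{1,\alpha}$ for $2\le p<2/(1-s)$. There are now versions of this theorem for the parabolic equation \cite{GJS2} and for part of the singular range \cite{Zha}.

The closest result to Theorem \ref{t:C1a} is by Giovagnoli and Jesus \cite{GJ}. They obtain $C^{1,\alpha}$ estimates for bounded right-hand sides when $2\le p<1/(1-s)$, and show that this range is optimal. Combined with the Lewy--Stampacchia inequality (see \cite{GM}), their theorem gives gradient regularity for \eqref{eq:main} in that smaller range, provided $(-\Delta_p)^s\varphi$ is bounded. To our knowledge, Theorem \ref{t:C1a} is otherwise new, and there is no earlier result on the optimal regularity or on the smoothness of the free boundary for any $p\ne2$.

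\subsection{Strategy of the proof}

The key idea comes from \cite{GJS}. The linearized kernel at $(x,y)$ is a power of the average slope of $u$ between $x$ and $y$. One can therefore follow a ray from $x$ up to a stopping time, before which this slope is known, and obtain a lower bound for the kernel. This bound drives a De Giorgi iteration on the measures of level sets, with no coercivity estimate.

In \cite{GJS} the idea is used near the maximum of $|\nabla u|$, where the slope starts far from zero. An obstacle forces us to measure the oscillation of $\nabla u$ from $\nabla\varphi$, and the extremal value may then be exactly the degenerate one. We stop the ray at a different time, namely when the average slope has crossed a given interval. The crossing has a definite cost even if the interval contains zero. The resulting estimates, in Section \ref{s:osc}, are invariant under the subtraction of affine functions.

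The \textbf{first stage} iterates these estimates and proves Theorem \ref{t:C1a}. It needs neither the Ishii--Lions method nor a separate nondegenerate case. It also gives compactness for blow-up sequences, uniformly up to the linear limit.

In the \textbf{second stage} we classify the blow-up limits, which solve a linear obstacle problem of order $2\sigma$. In \cite{CRS}, blow-ups are convex because the solution is semiconvex. We have no such estimate, so we prove that every global solution is convex. The argument is an integral variant of the Bernstein technique of \cite{RTW}.

In the \textbf{third stage} we return to the nonlinear equation and show that flat free boundaries are $C^{1,\alpha}$. We follow the scheme of \cite{CRS,FRS}, and adapt the boundary Harnack argument of \cite{RS3} and the barriers of \cite{RS2} to a kernel that depends on $u$.

We first work with Lipschitz solutions. Section \ref{s:weak}, which relies only on Sections \ref{s:prelim} and \ref{s:osc}, shows that weak solutions are Lipschitz. The example of Theorem \ref{t:sharp} is in Section \ref{s:sharp}.

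\section{Preliminaries}\label{s:prelim}

Except in Section \ref{s:sharp}, we assume $p\ge2$ and $\sigma>0$. We write
\[
\A=(-\Delta_p)^s,\qquad J(t)=|t|^{p-2}t,\qquad \Delta_hv=v(\cdot+h)-v,\qquad\gamma_*=\min\{1,2\sigma\}.
\]

\subsection{Weak solutions}

Let $L^{p-1}_{sp}$ be the space of functions with $\int|u|^{p-1}(1+|y|)^{-d-sp}\dd y<\infty$, and let $\Tail(u)^{p-1}=\int_{B_2^c}|u|^{p-1}|y|^{-d-sp}\dd y$. Set
\[
\langle\A u,\psi\rangle=\frac12\iint\frac{J(u(x)-u(y))(\psi(x)-\psi(y))}{|x-y|^{d+sp}}\dd x\dd y .
\]
A function $u\in W^{s,p}_{loc}(B_2)\cap L^{p-1}_{sp}\cap C(B_2)$ is a \emph{weak solution} of \eqref{eq:main} if $u\ge\varphi$ in $B_2$ and $\langle\A u,\psi\rangle\ge0$ for all $0\le\psi\in C_c^\infty(B_2)$, with equality when $\supp\psi\subset\Omega$. Solutions of the variational problem with a continuous obstacle have these properties \cite{KKP}. By approximation we may use Lipschitz test functions, and equality holds when $\psi=0$ outside $\Omega$.

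\subsection{The equation for increments}

We need a class of equations that is preserved when we subtract an affine function. Fix $\xi\in\R^d$ and $\tau\ge0$ with $|\xi|+\tau=1$. For a locally Lipschitz function $W$, define the symmetric kernels
\[
K_W(x,y)=(p-1)\left|\frac{\xi\cdot(y-x)+\tau(W(y)-W(x))}{|y-x|}\right|^{p-2}\frac1{|x-y|^{d+2\sigma}},\qquad K_W^h=\int_0^1K_{W+t\Delta_hW}\dd t,
\]
and, for $T\in(0,\infty]$, the form
\[
\E^h_T(v,\psi)=\frac12\iint_{|x-y|<T}(v(x)-v(y))(\psi(x)-\psi(y))K_W^h(x,y)\dd x\dd y .
\]

\begin{definition}
A function $W\ge\phi$ is a \emph{solution in $B_\rho$ with obstacle $\phi$, range $T$ and error $F$} if, for all sufficiently small $h\in\R^d$,
\begin{equation}\label{eq:incr}
\E^h_T(\Delta_hW,\psi)\le F|h|\int\psi
\end{equation}
for every Lipschitz $\psi\ge0$, compactly supported in $B_\rho$, that vanishes at all points $x$ where $W(x+h)=\phi(x+h)$.
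\end{definition}

Lipschitz solutions of \eqref{eq:main} belong to this class, with $(\xi,\tau)=(0,1)$. To see this, suppose that $|u|\le3$ in $B_{7/4}$ and that the norm of $u$ in $L^{p-1}_{sp}$ is at most $C$. For $T\le1/4$, $x\in B_{5/4}$ and $|t|\le3$, let
\[
H(x,t)=\int_{|y-x|>T}J(t-u(y))|x-y|^{-d-sp}\dd y .
\]
This function is nondecreasing in $t$, and it is Lipschitz in $(x,t)$ with constant $CT^{-1-sp}$. Since $sp=2\sigma+p-2$, the fundamental theorem of calculus gives
\begin{equation}\label{eq:split}
\langle\A u(\cdot+h)-\A u,\psi\rangle=\E_T^h(\Delta_hu,\psi)+\int\big[H(x+h,u(x+h))-H(x,u(x))\big]\psi(x)\dd x .
\end{equation}
The left-hand side is nonpositive for the test functions in the definition. Thus \eqref{eq:incr} holds with $F=CT^{-1-sp}(1+\Lip u)$.

\subsection{Scaling}

Let $W$ be a solution with range $T$ and error $F$. The following two rules are checked directly.

(R1) The function $\big(W(x_0+\lambda x)-\lambda\zeta\cdot x\big)/(\lambda M)$, with the obstacle transformed in the same way, is a solution with range $T/\lambda$ and error $F\lambda^{2\sigma}/(M\kappa^{p-2})$. Here $\kappa=|\xi+\tau\zeta|+\tau M$, and the new parameters are $(\xi+\tau\zeta)/\kappa$ and $\tau M/\kappa$.

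(R2) Let $0\le\gamma<2\sigma$. Suppose that $\tau|\nabla W|\le A$ and $|\nabla W|\le A(1+|x|)^\gamma$ on the region involved in \eqref{eq:incr}. Then in $B_2$ we may lower the range to any $T'\ge1$, if we add $C(A,\gamma)\,(T')^{\gamma-2\sigma}$ to the error.

\subsection{Stable operators}

For $\xi\ne0$, let $L_\xi$ be the translation invariant operator
\[
L_\xi v(x)=\mathrm{P.V.}\int(v(x)-v(x+z))K_\xi(z)\dd z,\qquad K_\xi(z)=(p-1)\frac{|\xi\cdot z|^{p-2}}{|z|^{d+2\sigma+p-2}} .
\]
It corresponds to $\tau=0$. It is a symmetric stable operator of order $2\sigma$, and its symbol is comparable to that of $(-\Delta)^\sigma$. We use three known facts. All functions in them are continuous and $O(|x|^\gamma)$ at infinity for some $\gamma<\gamma_*$, and the equations hold weakly.

\begin{enumerate}
\item[(S1)] If $L_\xi v=0$ in $\R^d$, then $v$ is constant. If $L_\xi v=0$ in $\{x\cdot\nu>0\}$ and $v=0$ elsewhere, then $v=c\,(x\cdot\nu)_+^\sigma$. See \cite[Theorems 2.1 and 4.1]{RS1}.
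\item[(S2)] For $|\nu|=1$ and $\sigma\le a<2\sigma$, we have $L_\xi(x\cdot\nu)_+^a=-c\,(x\cdot\nu)^{a-2\sigma}$ in $\{x\cdot\nu>0\}$. Here $c=0$ if $a=\sigma$. If $a>\sigma$, then $c$ is bounded above and away from zero, uniformly in $\nu$ and in $1/2\le|\xi|\le2$. This reduces to the one-dimensional computation for $(-\Delta)^\sigma$; see \cite{RS2}.
\item[(S3)] The heat kernel of $L_\xi$ satisfies $p_t(x)\le Ct\,(t^{1/(2\sigma)}+|x|)^{-d-2\sigma}$ \cite{GH}. If $U\ge0$ and $L_\xi U\le0$ in $\R^d$, then $p_t*U$ is nondecreasing in $t$. Hence $U\equiv0$ if the averages of $U$ over $B_R$ tend to zero as $R\to\infty$.
\end{enumerate}

\section{Reducing the oscillation of the gradient}\label{s:osc}

In this section $T\ge1$, the function $W$ is $1$-Lipschitz in $B_{T+4}$, $e$ is a unit vector and $v=\p_eW$. No constant depends on $T$, $\xi$ or $\tau$.

We say that a level $k$ is \emph{admissible with error $F$} if \eqref{eq:incr} holds for $h=te$, for all small $t>0$, with
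\[
\psi=\eta^2(\Delta_{te}W-k't)_+,
\]
for all $k'\ge k$ and all Lipschitz $\eta$ compactly supported in $B_2$. If $W$ is a solution in $B_2$, every level $k\ge\Lip(\phi,B_3)$ is admissible, because $\Delta_hW(x)>\Delta_h\phi(x)$ implies $W(x+h)>\phi(x+h)$. If $W>\phi$ in $B_3$, all levels are admissible.

Our goal is the following lemma.

\begin{lemma}\label{l:main}
For every $\theta\in(0,1)$ there are $T_0\ge4$, $F_0\in(0,1]$ and $\delta\in(0,1/2]$, depending on $\theta$, $d$, $s$ and $p$, with the following property. If $T\ge T_0$, the level $1/2$ is admissible with error $F_0$, and
\[
\osc_{B_4}\,(W-e\cdot x)>\theta,
\]
then $\p_eW\le1-\delta$ almost everywhere in $B_{1/2}$.
\end{lemma}

\subsection{The gap term}

Define
\[
\Gamma_k(x)=\int_{B_T(x)}(k-v(y))_+K_W(x,y)\dd y .
\]
This is the cross term of the nonlocal energy inequality, as in \cite{CCV}. It is the only positive term that we keep.

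\begin{lemma}\label{l:cacc}
Let $k\le1$ be admissible with error $F$, and let $V=(v-k)_+$. If $0\le\eta\le1$ is Lipschitz and compactly supported in $B_2$, then
\[
\int\eta^2V\,\Gamma_k\le C(1-k)\left(1+\|\nabla\eta\|_\infty^2\right)\int_{\supp\eta}V+F\int\eta^2V .
\]
\end{lemma}

\begin{proof}
Let $v_t=\Delta_{te}W/t$, $V_t=(v_t-k)_+$, $U_t=(k-v_t)_+$ and $\psi=\eta^2V_t$. We have
\begin{align*}
(v_t(x)-v_t(y))(\psi(x)-\psi(y))={}&\big((\eta V_t)(x)-(\eta V_t)(y)\big)^2-V_t(x)V_t(y)(\eta(x)-\eta(y))^2\\
&+\psi(x)U_t(y)+\psi(y)U_t(x).
\end{align*}
Insert this in \eqref{eq:incr} and discard the first square. In the second term, one of the two points lies in $\supp\eta$. At the other one we use $V_t\le1-k$. Since $K^{te}_W\le(p-1)|x-y|^{-d-2\sigma}$, this term contributes at most $C(1-k)(1+\|\nabla\eta\|_\infty^2)\int_{\supp\eta}V_t$. Now let $t\to0$. We have $v_t\to v$ almost everywhere and $K_W^{te}\to K_W$, so Fatou's lemma gives the result.
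\end{proof}

\subsection{Stopping along rays}

Let $S_\eps=\{\nu\in S^{d-1}:|\nu-e|\le\eps\}$. The next lemma is our version of the stopping time argument in \cite[Section 4]{GJS}.

\begin{lemma}\label{l:ray}
Let $x\in B_2$ be a point of differentiability of $W$ with $v(x)>k$. Let $0<\eps\le1$ and $0<|t_0|\le T$. Suppose that
\[
\frac{W(x+t_0\nu)-W(x)}{t_0}\le k-2\eps
\]
for all $\nu$ in a set $S\subset S_\eps$ with $|S|\ge|S_\eps|/2$. Then $\Gamma_k(x)\ge c\,\eps^{d(p-1)}|t_0|^{-2\sigma}$.
\end{lemma}

\begin{proof}
Replacing $W$ by $-W(2x-\cdot)$, we may assume $t_0>0$. Fix $\nu\in S$ such that $W$ is differentiable at $x+t\nu$ for almost every $t$. Almost every direction has this property. Consider the average slope
\[
m(t)=\frac{W(x+t\nu)-W(x)}t\in[-1,1].
\]
It satisfies $m(0+)>k-\eps$ and $tm'(t)=\p_\nu W(x+t\nu)-m(t)$. Along the ray, the kernel is $G(m(t))\,t^{-d-2\sigma}$, where $G(m)=(p-1)|\xi\cdot\nu+\tau m|^{p-2}$.

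Let $t_2\le t_0$ be the first time at which $m=k-2\eps$, and let $t_1$ be the last time before $t_2$ at which $m=k-\eps$. On $(t_1,t_2)$ we have $m\le k-\eps$. Since $\p_\nu W\ge v-\eps$, it follows that $-tm'(t)\le k-v(x+t\nu)$ there. Therefore
\[
\int_0^{t_0}(k-v(x+t\nu))_+\frac{G(m(t))}{t^{1+2\sigma}}\dd t\ge t_0^{-2\sigma}\int_{t_1}^{t_2}(-m')_+G(m)\dd t\ge t_0^{-2\sigma}\int_{k-2\eps}^{k-\eps}G(m)\dd m .
\]
The last integral is at least $c\,\eps^{p-1}(|\xi\cdot\nu|+\tau)^{p-2}$. Indeed, if $|\xi\cdot\nu|\ge2\tau$, then $|\xi\cdot\nu+\tau m|\ge|\xi\cdot\nu|/2$ on the whole interval. Otherwise we use that the integral is at least $c\,\tau^{p-2}\eps^{p-1}$, wherever the zero of $G$ may be.

Because $|\xi|+\tau=1$, the set $\{\nu:|\xi\cdot\nu|+\tau<t\}$ has measure at most $Ct$. Hence
\[
\int_S(|\xi\cdot\nu|+\tau)^{p-2}\dd\nu\ge c|S|^{p-1}\ge c\,\eps^{(d-1)(p-1)} .
\]
We conclude by writing $\Gamma_k(x)$ in polar coordinates.
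\end{proof}

\subsection{De Giorgi's iteration}

The following bound holds at every level, not only near the maximum of $v$.

\begin{lemma}\label{l:sup}
There are $c_0,n_0>0$, depending on $d$, $s$ and $p$, such that the following holds. Let $k\ge-1$ be admissible with error $1$, and let $0<\eps\le1$. If $|\{v>k\}\cap B_1|\le c_0\eps^{n_0}$, then $v\le k+\eps$ almost everywhere in $B_{1/2}$.
\end{lemma}

\begin{proof}
Let
\[
k_j=k+\eps(1-2^{-j}),\qquad r_j=\tfrac12+2^{-j-1},\qquad A_j=\{v>k_j\}\cap B_{r_j},\qquad a_j=|A_j| .
\]
Set also $\eps_j=(k_{j+1}-k_j)/5$ and $k'=k_j+4\eps_j$. We claim that, with $n=d(p-1)+7$,
\begin{equation}\label{eq:rec}
a_{j+1}\le C\eps_j^{-n}a_j^{1+2\sigma/d}.
\end{equation}
We may assume $a_{j+1}>0$, so that $k'\le1$. Let $t_j=C_0a_j^{1/d}\eps_j^{-2}$, with $C_0$ large. If $t_j>2^{-j-2}$, then $a_{j+1}\le a_j(2^{j+2}t_j)^{2\sigma}$, and \eqref{eq:rec} follows.

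Suppose that $t_j\le2^{-j-2}$, and let $x\in A_{j+1}$. Segments of length $t_j$ starting at $x$ stay in $B_{r_j}$. In polar coordinates,
\[
\int_{S^{d-1}}|\{t>0:x+t\nu\in A_j\}|^d\dd\nu\le d\,a_j .
\]
Thus, for half of the directions $\nu\in S_{\eps_j}$, the segment $[x,x+t_j\nu]$ meets $A_j$ in a set of length at most $C(a_j\eps_j^{1-d})^{1/d}\le\eps_jt_j/2$. We have $v\le k_j$ on the rest of the segment, and $v\le k_j+2$ on all of it. So the average slope of $W$ along it is at most $k_j+2\eps_j=k'-2\eps_j$. Lemma \ref{l:ray} gives
\[
\Gamma_{k'}\ge c\,\eps_j^{d(p-1)}t_j^{-2\sigma}\quad\text{almost everywhere in }A_{j+1}.
\]
Apply Lemma \ref{l:cacc} at the level $k'$, with a cutoff between $B_{r_{j+1}}$ and $B_{r_j}$. Since $v-k'\ge\eps_j$ in $A_{j+1}$, we obtain
\[
c\,\eps_j^{d(p-1)+1}t_j^{-2\sigma}a_{j+1}\le C4^ja_j,
\]
which implies \eqref{eq:rec}. By the standard lemma on fast geometric convergence, $a_j\to0$ if $a_0\le c_0\eps^{nd/(2\sigma)}$.
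\end{proof}

\begin{proof}[Proof of Lemma \ref{l:main}]
Let $T_0=144/\theta$ and $x\in B_2$. There is $y\in B_4$ with $|W(y)-W(x)-e\cdot(y-x)|\ge\theta/2$. Suppose first that $W(y)-W(x)\le e\cdot(y-x)-\theta/2$. Since $|x+T_0e-y|\le T_0-e\cdot(y-x)+36/T_0$, we find
\[
W(x+T_0e)\le W(y)+|x+T_0e-y|\le W(x)+T_0-\theta/4 .
\]
In the opposite case we obtain $W(x-T_0e)\ge W(x)-T_0+\theta/4$ in the same way. Let $\eps=\theta/(16T_0)$. In either case there is $t_0\in\{T_0,-T_0\}$ such that
\[
\frac{W(x+t_0\nu)-W(x)}{t_0}\le1-3\eps\quad\text{for all }\nu\in S_\eps .
\]
Let $0<\delta_1\le\eps$ and $k=1-\delta_1$. By Lemma \ref{l:ray}, $\Gamma_k\ge c_1$ almost everywhere in $\{v>k\}\cap B_2$. The constant $c_1\in(0,1)$ depends on $\theta$ but not on $\delta_1$. We set $F_0=c_1/2$.

Fix an integer $n>n_0$. With $V=(v-k)_+$, Lemma \ref{l:cacc} gives
\[
\int_{B_r}V\le\frac{Cn^2\delta_1}{c_1}\int_{B_{r+1/(2n)}}V\qquad\text{for }1\le r\le\tfrac32 .
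\]
Using this $n$ times, together with $V\le\delta_1$, we get $|\{v>1-\delta_1/2\}\cap B_1|\le C(n,\theta)\,\delta_1^n$. For small $\delta_1$ this is less than $c_0(\delta_1/4)^{n_0}$. Lemma \ref{l:sup} then shows that $v\le1-\delta_1/4$ in $B_{1/2}$.
\end{proof}

\section{First stage: H\"older continuity of the gradient}\label{s:stage1}

The main estimate of this section is uniform in $(\xi,\tau)$.

\begin{proposition}\label{p:C1a}
Let $M\ge1$, and let $W$ be a solution in $B_2$ with range $1$ and error $M$. Assume that $|\nabla W|\le M$ in $B_4$, and that either $\|\nabla\phi\|_{C^\beta(B_4)}\le M$ or $W>\phi$ in $B_4$. Then $[\nabla W]_{C^\alpha(B_1)}\le CM$, where $\alpha>0$ and $C$ depend only on $d$, $s$, $p$ and $\beta$.
\end{proposition}

\begin{proof}
Fix a small $\theta\in(0,1/2)$, let $T_0$, $F_0$ and $\delta$ be given by Lemma \ref{l:main}, and let $T\ge T_0$ be large. Call $W$ \emph{normalized} if it is $1$-Lipschitz in $B_{2T}$, it is a solution in $B_2$ with range $T$ and error $F_0$, and one of the following holds:
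\[
\text{(O1)}\quad|\nabla\phi(x)|\le\tfrac12\big(|x|/4\big)^\beta\ \text{ in }B_4,\qquad\qquad\text{(O2)}\quad W>\phi\ \text{ in }B_3 .
\]

We claim that for every normalized $W$ there is a vector $\zeta$ such that
\[
|\nabla W-\zeta|\le1-\delta\quad\text{in }B_{1/2},
\]
where either $\zeta=0$, or $|\zeta|=1$ and (O2) holds.

The level $1/2$ is admissible. If $\osc_{B_4}(W-e\cdot x)>\theta$ for every unit vector $e$, the claim with $\zeta=0$ follows from Lemma \ref{l:main}. Suppose then that $\osc_{B_4}(W-e\cdot x)\le\theta$ for some $e$. Under (O1), a contact point $x\in B_3$ would satisfy
\[
W(x-e)\ge\phi(x-e)\ge W(x)-\tfrac12,
\]
which contradicts $\theta<1/2$. So (O2) holds, and all levels are admissible. Moreover,
\[
\int_{B_4}|\nabla W-e|^2\le2\int_{B_4}\p_e(e\cdot x-W)\le C\theta .
\]
If $\theta$ is small, Lemma \ref{l:sup} applies in every direction $e'$, with $k=e\cdot e'+1/4$ and $\eps=1/4$. It gives $|\nabla W-e|\le1/2$ in $B_{1/2}$, and proves the claim with $\zeta=e$.

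Now apply (R1) with this $\zeta$, the factor $1-\delta$, and a small $\lambda\le1/(4T)$. We have $\kappa\ge1/6$, and the new function has gradient at most $4$ in $B_{2T/\lambda}$. By (R2), it is a solution with range $T$ and error $C\lambda^{2\sigma}F_0+CT^{-2\sigma}$. This is at most $F_0$ if we choose first $T$ large and then $\lambda$ small. Condition (O2) is preserved. So is (O1), when $\zeta=0$ and $2\lambda^\beta\le1$. Thus the new function is normalized. By induction, the oscillation of $\nabla W$ in $B_{\lambda^j}$ is at most $2(1-\delta)^j$.

Finally, let $W$ be as in the statement and let $x_0\in B_1$. Apply (R1) with the factor $2M$, a small fixed $\lambda$, and $\zeta=\nabla\phi(x_0)$, or $\zeta=0$ if there is no contact. Here $\kappa\ge1$. After using (R2) we obtain a normalized function, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C1a}]
By homogeneity we may assume that the sum of the three norms is $1$. By scaling and covering, it suffices to prove the estimate in $B_{1/4}$. Proposition \ref{p:lip} gives $\Lip(u,B_1)\le C$. By \eqref{eq:split} with $T=1/4$, the function $4u(x/4)$ satisfies the hypotheses of Proposition \ref{p:C1a} with $M=C$.
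\end{proof}

\section{Second stage: global solutions of the linear problem}\label{s:stage2}

Fix a unit vector $\xi$ and write $L=L_\xi$. We call $W$ a \emph{global solution} if $W\ge0$, $W(0)=0$, $|\nabla W|\le C(1+|x|)^\gamma$ for some $\gamma<\gamma_*$, and
\begin{equation}\label{eq:global}
L(\Delta_hW)\le0\quad\text{weakly in }\{x:W(x+h)>0\},\qquad\text{for every }h\in\R^d .
\end{equation}
By (R2) and Proposition \ref{p:C1a} with $\tau=0$, global solutions are $C^1$, and a family of them with a common growth bound is precompact in $C^1_{loc}$. Each derivative $\p_eW$ vanishes on $\{W=0\}$ and satisfies $L\p_eW=0$ in $\{W>0\}$.

\begin{proposition}\label{p:class}
Every global solution has the form $W=c\,(x\cdot\nu-b)_+^{1+\sigma}$, with $c\ge0$, $b\ge0$ and $|\nu|=1$.
\end{proposition}

\subsection{Convexity}

\begin{lemma}\label{l:convex}
Every global solution $W$ is convex, and $\nabla W\in H^\sigma_{loc}$.
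\end{lemma}

\begin{proof}
Let $\eta_R$ be a standard cutoff between $B_R$ and $B_{2R}$. Suppose that $U\ge0$ is locally Lipschitz, $LU\le0$ in $\R^d$, and $\|U\|_{L^2(B_R)}\le AR^{d/2+a}$ for $R\ge1$, where $a<2\sigma$. Testing with $\eta_R^2U$ gives
\[
[\eta_RU]_{H^\sigma}^2\le C\iint U(x)U(y)\frac{(\eta_R(x)-\eta_R(y))^2}{|x-y|^{d+2\sigma}}\dd x\dd y\le CA^2R^{d+2a-2\sigma}.
\]
By interpolation,
\begin{equation}\label{eq:Htheta}
[\eta_RU]_{H^\theta}\le CAR^{d/2+a-\theta}\qquad\text{for }0<\theta\le\sigma .
\end{equation}

If a locally Lipschitz function is a subsolution on the set where it is positive, its positive part is a subsolution in $\R^d$. Since $W\ge0$, it follows from \eqref{eq:global} that $(\Delta_hW)_+$ and $(\Delta_hW)_-$ are subsolutions. For $|h|\le1$ they satisfy \eqref{eq:Htheta} with $a=\gamma$ and $A=C|h|$. Dividing by $|h|$, we see that $\nabla W\in H^\sigma_{loc}$.

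Fix $|h|\le1$, and let
\[
D=2W-W(\cdot+h)-W(\cdot-h)=\Delta_{-h}\Delta_hW .
\]
By \eqref{eq:global}, $LD\le0$ in $\{W>0\}$, and this set contains $\{D>0\}$. So $D_+$ is also a subsolution. Assume that $\|D_+\|_{L^2(B_R)}\le CR^{d/2+a}$ for $R\ge1$, which is true with $a=\gamma$. Take $\theta=\gamma_*/2\le\sigma$. Since $2\theta\le1$, the symbol of $\Delta_{-h}$ at the frequency $\omega$ is bounded by $2|\omega|^{2\theta}$. By Plancherel's theorem and \eqref{eq:Htheta},
\[
\int\eta_RD_+^2=\int\eta_RD_+\,\Delta_{-h}(\eta_{4R}\Delta_hW)\le C[\eta_RD_+]_{H^\theta}[\eta_{4R}\Delta_hW]_{H^\theta}\le CR^{d+a+\gamma-\gamma_*}.
\]
Thus $a$ can be replaced by $(a+\gamma-\gamma_*)/2$. The iterates converge to $\gamma-\gamma_*<0$, so $a$ becomes negative after finitely many steps. By (S3), $D_+\equiv0$. Since $h$ was arbitrary, $W$ is convex.
\end{proof}

\subsection{Almost positive solutions}

The next lemma is a version of an argument in \cite{CRS,RS3}. We state it for a general kernel, since we need it again in Section \ref{s:stage3}. Let $\LL V(x)=\mathrm{P.V.}\int(V(x)-V(y))K(x,y)\dd y$. An inequality for $\LL V$ holds \emph{in the viscosity sense} if it holds at each point where a $C^2$ function touches $V$ from the appropriate side, once $V$ is replaced by that function in a small ball. Continuous weak solutions of $LV=0$ are viscosity solutions, as one sees by mollification.

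Fix a smooth function $0\le\chi\le1$ with $\chi=0$ in $B_{1/2}$ and $\chi=1$ outside $B_{3/4}$.

\begin{lemma}\label{l:pos}
Given $\mu,\Lambda>0$, there is $\eps>0$ with the following property. Assume that $0\le K\le\Lambda|x-y|^{-d-2\sigma}$, that $|\LL\chi|\le\Lambda$ in $B_1$, and that
\[
\int_EK(x,y)\dd y\ge\Lambda^{-1}\quad\text{whenever }x\in B_1,\ E\subset B_1,\ |E|\ge\mu .
\]
Let $V$ be continuous in $\overline B_1$, with $\LL V\ge-\eps$ in $\{V<0\}\cap B_1$ in the viscosity sense. If
\[
V\ge-\eps\ \text{ in }B_1,\qquad\int_{B_1^c}\frac{V_-(y)}{|y|^{d+2\sigma}}\dd y\le\eps,\qquad|\{V\ge\mu\}\cap B_1|\ge\mu,
\]
then $V\ge0$ in $B_{1/2}$.
\end{lemma}

\begin{proof}
Otherwise $V+2\eps\chi$ has a negative minimum $m$ over $\overline B_1$, at some $x\in B_{3/4}$ with $V(x)<0$. The function $Z=V+2\eps\chi-m$ vanishes at $x$, is nonnegative in $B_1$, and satisfies $Z\ge V$ everywhere. Testing with $m-2\eps\chi$ in a small ball around $x$ where $V<0$, we get
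\[
-\eps\le2\eps\Lambda-\mu/\Lambda+C\Lambda\eps .
\]
This is false for small $\eps$.
\end{proof}

The kernel $K_\xi$ satisfies the hypotheses for every $\mu$. To check the lower bound, remove from $E$ the thin slab where $|\xi\cdot(y-x)|\le c\mu$.

\subsection{Proof of Proposition \ref{p:class}}

Let $W\not\equiv0$. We first construct a blow-down. Fix $\gamma'\in(\gamma,\gamma_*)$, let $N(R)=\sup_{B_R}|\nabla W|$, and let $R_k$ maximize $R^{-\gamma'}N(R)$ over $R\ge k$. The global solutions
\[
W_k(x)=\frac{W(R_kx)}{R_kN(R_k)}
\]
satisfy $|\nabla W_k|\le(1+|x|)^{\gamma'}$. A subsequence converges in $C^1_{loc}$ to a global solution $W_\infty\not\equiv0$.

Consider the closed convex cone $\mathcal C=\{e:\p_eW\ge0\text{ in }\R^d\}$. We claim that
\begin{equation}\label{eq:cone}
\text{if }\p_eW_\infty\ge0\text{ and }\p_eW_\infty\not\equiv0,\text{ then }e\text{ is an interior point of }\mathcal C .
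\end{equation}
Indeed, take $\rho\ge2$ such that $\p_eW_\infty\not\equiv0$ in $B_\rho$. For all $e'$ near $e$ and all large $k$, Lemma \ref{l:pos} applies to $(\p_{e'}W_k)(\rho x)$. It gives $\p_{e'}W\ge0$ in $B_{R_k}$, and we let $k\to\infty$.

\emph{Case 1: some $e$ satisfies the hypothesis of \eqref{eq:cone}.} Then $\mathcal C$ has nonempty interior, and $\mathcal C\ne\R^d$. By \eqref{eq:cone}, the boundary of $\mathcal C$ lies in the proper subspace $\{e:\p_eW_\infty\equiv0\}$. Hence $\mathcal C$ is a half-space $\{e\cdot\nu\ge0\}$, and $W$ is a nondecreasing function of $x\cdot\nu$. Its zero set is $\{x\cdot\nu\le b\}$ for some $b\ge0$. The conclusion follows by applying (S1) to $\p_\nu W$.

\emph{Case 2: no $e$ does.} By Lemma \ref{l:convex}, $W_\infty$ is convex, and so is $\Sigma=\{W_\infty=0\}$. As $R\to\infty$, the sets $\Sigma/R$ decrease to a closed cone $E$. If $y\in E$, then $W_\infty$ vanishes on the ray through $y$, and convexity gives $\p_yW_\infty\le0$ everywhere. In the present case this forces $\p_yW_\infty\equiv0$. So $E$ lies in a proper subspace.

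Let $W'\not\equiv0$ be a blow-down of $W_\infty$. Passing to the limit in \eqref{eq:global}, we get $L\Delta_hW'\le0$ outside $E-h$. By Lemma \ref{l:convex}, $\Delta_hW'\in H^{1+\sigma}_{loc}\subset H^{2\sigma}_{loc}$, so $L\Delta_hW'$ is a function in $L^2_{loc}$. As $|E|=0$, the inequality holds in all of $\R^d$. Replacing $h$ by $-h$, we obtain $L\Delta_hW'=0$. By (S1), $W'$ is affine. Since $W'\ge0=W'(0)$, it vanishes identically. Thus Case 2 cannot occur. \qed

\section{Third stage: the free boundary}\label{s:stage3}

Let $u$ and $\varphi$ be as in Theorem \ref{t:main}, and fix a point where $\nabla u\ne0$. We translate this point to the origin, dilate, and multiply by a constant. By Theorem \ref{t:C1a} and \eqref{eq:split}, we may then assume that
\[
u\in C^{1,\alpha}(\overline B_{10}),\qquad\varphi\in C^3(\overline B_{10}),\qquad\tfrac12\le|\nabla u|\le2\ \text{ in }B_{10},
\]
and that $u$ is a solution in $B_8$ with range $1$ and some error $F$. From now on, constants may depend on these data. Let $w=u-\varphi$, and define
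\[
N(x_0,r)=\sup_{B_r(x_0)\cap B_{10}}|\nabla w-\nabla w(x_0)|,\qquad W_{x_0,r}(x)=\frac{w(x_0+rx)-w(x_0)-r\nabla w(x_0)\cdot x}{rN(x_0,r)} .
\]
At free boundary points, $w(x_0)=0$ and $\nabla w(x_0)=0$. For $0<\gamma<\gamma_*$, we call $(x_0,r)$ a \emph{$\gamma$-scale} if
\[
N(x_0,r)\ge r^\gamma\qquad\text{and}\qquad N(x_0,Rr)\le2R^\gamma N(x_0,r)\quad\text{for all }R\ge1 .
\]
These arise as follows. Let $A\ge1$, and suppose that $N(x_0,r)>Ar^\gamma$ for some $r$. Then the largest $r$ with $N(x_0,r)=Ar^\gamma$ is a $\gamma$-scale, and $r\le CA^{-1/\gamma}$.

The purpose of this section is to prove the following result.

\begin{proposition}\label{p:flat}
Let $\sigma<\gamma<\gamma_*$. There are positive constants $r_0$, $\alpha$ and $C$ with the following property. Let $(x_0,r)$ be a $\gamma$-scale with $x_0\in\p\Omega\cap B_1$ and $r\le r_0$, and let $W=W_{x_0,r}$. After a rotation,
\[
\{W>0\}\cap B_1=\{x_d>g(x')\}\cap B_1,\qquad\text{where }\|g\|_{C^{1,\alpha}}\le C,
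\]
and
\[
C^{-1}(x_d-g(x'))_+^\sigma\le\p_dW\le|\nabla W|\le C(x_d-g(x'))_+^\sigma\quad\text{in }B_{1/2}.
\]
\end{proposition}

\subsection{Blow-ups and almost optimal regularity}

\begin{lemma}\label{l:blow}
Let $(x_k,r_k)$ be $\gamma$-scales with $x_k\in B_6$ and $r_k\to0$, and let $\Omega_k=(\Omega-x_k)/r_k$. Assume either that $x_k\in\p\Omega$ for all $k$, or that $B_k\subset\Omega_k$ for all $k$. Then a subsequence of $W_{x_k,r_k}$ converges in $C^1_{loc}(\R^d)$ to a function $W$ with
\[
\sup_{B_1}|\nabla W|=1,\qquad|\nabla W|\le2(1+|x|)^\gamma .
\]
Moreover, there is a unit vector $\xi$ such that $L_\xi\Delta_hW\le0$ in $U-h$, for every $h$ and every open set $U$ whose compact subsets lie in $\Omega_k$ for large $k$. In particular, $W$ is a global solution in the first case.
\end{lemma}

\begin{proof}
Let $M_k=N(x_k,r_k)$, so that $r_k^\gamma\le M_k\to0$. Apply (R1) to $u$ with $\lambda=r_k$, $\zeta=\nabla u(x_k)$ and $M=M_k$. Up to a constant, the resulting function is $W_{x_k,r_k}+\phi_k$, where
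\[
\phi_k(x)=\frac{\varphi(x_k+r_kx)-\varphi(x_k)-r_k\nabla\varphi(x_k)\cdot x}{r_kM_k},\qquad|D^2\phi_k|\le Cr_k^{1-\gamma}\to0 .
\]
In the first case its obstacle is $\phi_k$. In the second case there is no contact in $B_k$. Its gradient is at most $C(1+|x|)^\gamma$ where it is defined, and $\tau_k$ times its gradient is bounded. The range is $1/r_k$, the error is at most $Cr_k^{2\sigma-\gamma}\to0$, and $\tau_k\to0$.

After rescaling and using (R2), Proposition \ref{p:C1a} gives uniform $C^{1,\alpha}$ bounds on every ball. Along a subsequence, the functions converge, $\xi_k\to\xi$, and the kernels converge pointwise to $K_\xi$. Since $\gamma<2\sigma$, we can pass to the limit in \eqref{eq:incr} by dominated convergence.
\end{proof}

\begin{lemma}\label{l:holder}
Let $0<\gamma\le\sigma$ and $\rho'<\rho\le6$. If $N(x_0,r)\le Cr^\gamma$ for all $x_0\in\p\Omega\cap B_\rho$ and all $r>0$, then $u\in C^{1,\gamma}(B_{\rho'})$. The hypothesis holds for every $\gamma<\sigma$.
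\end{lemma}

\begin{proof}
If $u\notin C^{1,\gamma}(B_{\rho'})$, there are $\gamma$-scales $(x_k,r_k)$ with $x_k\in B_{\rho'}$, $r_k\to0$ and $N(x_k,r_k)/r_k^\gamma\to\infty$. Let $d_k=\dist(x_k,\p\Omega)$. If $d_k<\rho-\rho'$, the hypothesis gives $N(x_k,r_k)\le C(r_k+d_k)^\gamma$. So in every case $d_k/r_k\to\infty$. Since $N(x_k,r_k)>0$, the ball $B_{d_k}(x_k)$ lies in $\Omega$. By Lemma \ref{l:blow} and (S1), the blow-up limit has constant increments. This is impossible, because $\nabla W(0)=0$ and $\sup_{B_1}|\nabla W|=1$.

If the hypothesis failed for some $\gamma<\sigma$, Lemma \ref{l:blow} would produce a nonzero global solution with $|\nabla W|\le2(1+|x|)^\gamma$. This contradicts Proposition \ref{p:class}.
\end{proof}

\subsection{The linearized equation}

Fix $\alpha_1$ with $\max\{0,2\sigma-1\}<\alpha_1<\sigma$. We now know that $u\in C^{1,\alpha_1}(B_5)$. This is enough to evaluate the linearized operator pointwise. Let $\LL$ be the operator with kernel
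\[
K(x,y)=K_u(x,y)\mathbf 1_{\{|x-y|<1\}} .
\]
For $p>2$ we have $\big||a+b|^{p-2}-|a|^{p-2}\big|\le C|b|(1+|a|^{p-3})$ when $a$ and $b$ are bounded, and $|\xi\cdot\nu|^{p-3}$ is integrable on the sphere. Thus, for $x\in B_4$ and $\xi=\nabla u(x)$,
\begin{equation}\label{eq:kernel}
\int_{S^{d-1}}|K(x,x+t\nu)-K_\xi(t\nu)|\dd\nu\le C\min\{1,t\}^{\alpha_1}\,t^{-d-2\sigma}.
\end{equation}
For $p=2$ this is trivial. Since $1+\alpha_1>2\sigma$, the function $\LL b$ is continuous near $x$ whenever $b$ is bounded, and $C^2$ near $x$.

\begin{lemma}\label{l:visc}
For every $e\in\R^d$ we have $|\LL\p_eu|\le F|e|$ and $|\LL\p_ew|\le C|e|$ in $\Omega\cap B_3$, in the viscosity sense.
\end{lemma}

\begin{proof}
Let $|e|=1$. Suppose that $b$ touches $v=\p_eu$ from above at $x\in\Omega\cap B_3$, in a ball $B\subset\Omega$. Extend $b$ by $v$ outside $B$, and assume that $\LL b(x)>F$. We may suppose that the contact is strict.

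Let $v_t=\Delta_{te}u/t$, and let $\LL_t$ be the operator with kernel $K_u^{te}\mathbf 1_{\{|x-y|<1\}}$. It is an average of operators that satisfy \eqref{eq:kernel} uniformly. Let $b_t=b-\eps$ in $B$ and $b_t=v_t$ outside $B$. By dominated convergence, $\LL_tb_t>F$ in a fixed small ball $B'$ around $x$, whenever $\eps$ and $t$ are small. Choosing first $\eps$ and then $t$, the function $\psi=(v_t-b_t)_+$ is Lipschitz, nonzero and supported in $B'$. By \eqref{eq:incr},
\[
0\le\E_1^{te}(v_t-b_t,\psi)\le\int(F-\LL_tb_t)\psi<0,
\]
which is absurd. The lower bound follows by replacing $e$ with $-e$. Finally, $\LL\p_e\varphi$ is bounded because $\varphi\in C^3$.
\end{proof}

When we work with $W_{x_0,r}$, we also write $\LL$ for the rescaled operator. It satisfies \eqref{eq:kernel} with the same constant. For small $r$ its kernel is uniformly close to some $K_\xi$ away from the diagonal on bounded sets, so Lemma \ref{l:pos} applies to it with uniform constants. At a $\gamma$-scale,
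\begin{equation}\label{eq:rhs}
|\LL\p_eW_{x_0,r}|\le Cr^{2\sigma-\gamma}|e|\quad\text{in the rescaled set }\Omega .
\end{equation}

\subsection{Flatness at all smaller scales}

For the rest of this section, fix $\sigma<\gamma<\gamma_*$.

\begin{lemma}\label{l:flat}
For each $\eps>0$ there is $r_0>0$ such that the following holds. Let $(x_0,r)$ be a $\gamma$-scale with $x_0\in\p\Omega\cap B_2$ and $r\le r_0$, and let $W=W_{x_0,r}$. Then there is a unit vector $\nu$ such that
\begin{enumerate}
\item[(a)] $|\nabla W-(x\cdot\nu)_+^\sigma\,\nu|\le\eps$ in $B_8$;
\item[(b)] $\p_eW\ge0$ in $B_8$ for all unit vectors $e$ with $e\cdot\nu\ge1/2$;
\item[(c)] $\p\{W>0\}\cap B_4\subset\{|x\cdot\nu|\le\eps\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take any sequence of such scales with $r_k\to0$. By Lemma \ref{l:blow} and Proposition \ref{p:class}, a subsequence $W_k$ converges to $W_\infty=c\,(x\cdot\nu-b)_+^{1+\sigma}$, with $c>0$ and $0\le b<1$. By \eqref{eq:rhs}, Lemma \ref{l:pos} applies to $(\p_eW_k)(16x)$, uniformly in $e$. This proves (b) for large $k$.

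Let $y_k\in\p\Omega_k\cap B_4$ converge to $y$. Then $\nabla W_\infty(y)=0$, so $y\cdot\nu\le b$. By (b), the set $\Omega_k$ contains the part of the cone $y_k+\{z:z\cdot\nu>|z|/2\}$ that lies in $B_8$. Hence $L_\xi\p_\nu W_\infty=0$ in the corresponding cone with vertex $y$. On the other hand, $L_\xi\p_\nu W_\infty<0$ in $\{x\cdot\nu<b\}$. Therefore $y\cdot\nu=b$. The choice $y_k=0$ shows that $b=0$, and (a) and (c) follow.
\end{proof}

Fix $\lambda\in(0,1/2]$ with $\lambda^{\gamma-\sigma}\le1/8$.

\begin{lemma}\label{l:persist}
If $r_0$ is small and $(x_0,r)$ is as in Proposition \ref{p:flat}, then $(y,\lambda^kr)$ is a $\gamma$-scale for every $y\in\p\Omega\cap B_{2r}(x_0)$ and every $k\ge1$.
\end{lemma}

\begin{proof}
Write $N=N(x_0,r)$. By (a) and (c), $|N(y,\rho r)/N-\rho^\sigma|\le\eps+\eps^\sigma$ for $\rho\le1$. For small $\eps$, this gives
\[
N(y,\lambda r)\ge\tfrac12\lambda^\sigma N\ge(\lambda r)^\gamma,
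\]
and also the growth condition for $R\le1/\lambda$. For $R\ge1/\lambda$,
\[
N(y,R\lambda r)\le N(x_0,3R\lambda r)\le6(R\lambda)^\gamma N\le2R^\gamma N(y,\lambda r).
\]
So $(y,\lambda r)$ is a $\gamma$-scale. We repeat the argument with the center fixed at $y$.
\end{proof}

\subsection{Proof of Proposition \ref{p:flat}}

Rotate so that $\nu=e_d$, and write $v_d=\p_dW$. By (b), in $B_8$ we have $|\nabla W|\le2v_d$ and $|\p_iW|\le v_d$ for $i<d$. By (b) and (c), the set $\{W>0\}\cap B_2$ is the epigraph of a Lipschitz function $g$ with $|g|\le\eps$. None of the constants below depends on $\eps$, once it is small.

\medskip
\emph{Step 1: the graph is $C^{1,\alpha}$.} Fix $y\in\p\{W>0\}\cap B_2$ and $v=\p_iW$ with $i<d$. We construct nested intervals $[a_k,b_k]$, of length $\omega_k=2\vartheta^{(k-k_0)_+}$, such that
\begin{equation}\label{eq:bh}
a_kv_d\le v\le b_kv_d\quad\text{in }B_{\lambda^k}(y).
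\end{equation}
The constants $\vartheta\in(3/4,1)$ and $k_0$ are chosen below. For $k\le k_0$ we take $[-1,1]$.

Assume \eqref{eq:bh} up to some $k\ge k_0$, and let $N_k=\sup_{B_{\lambda^k}(y)}|\nabla W|$. By Lemmas \ref{l:persist} and \ref{l:flat}, we have $v_d\ge N_k/8$ in a fixed fraction of $B_{\lambda^k}(y)$. In half of that set, one of the inequalities $v\ge\frac12(a_k+b_k)v_d$ and $v\le\frac12(a_k+b_k)v_d$ holds. The two cases are symmetric, so assume the first. Define
\[
V(x)=\frac1{N_k}\left(\frac{v-a_kv_d}{\omega_k}-(1-\vartheta)v_d\right)(y+\lambda^kx),
\]
and set $V=0$ beyond the range of the operator. Then $V\ge1/32$ in a fixed fraction of $B_1$. For $0\le j\le k$, the induction hypothesis and the growth condition at the scale $\lambda^k$ give
\[
V\ge-2(\vartheta^{-j}-\vartheta)\lambda^{-j\gamma}\quad\text{in }B_{\lambda^{-j}} .
\]
For $j>k$, the growth condition gives $|V|\le C\vartheta^{-j}\lambda^{-j\gamma}$ in $B_{\lambda^{-j}}$. Hence $V\ge-2(1-\vartheta)$ in $B_1$, and
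\[
\int_{B_1^c}\frac{V_-(x)}{|x|^{d+2\sigma}}\dd x\le C\sum_{j\ge1}(\vartheta^{-j}-\vartheta)\lambda^{j(2\sigma-\gamma)}+C\sum_{j>k_0}\vartheta^{-j}\lambda^{j(2\sigma-\gamma)} .
\]
By \eqref{eq:rhs}, $|\LL V|\le C\vartheta^{-k}\lambda^{k(2\sigma-\gamma)}$ in $\{V\ne0\}\cap B_1$. All these quantities are small if we choose $\vartheta$ close to $1$ and then $k_0$ large. Lemma \ref{l:pos} gives $V\ge0$ in $B_{1/2}$. This is \eqref{eq:bh} for $k+1$, with $a_{k+1}=a_k+(1-\vartheta)\omega_k$ and $b_{k+1}=b_k$.

By \eqref{eq:bh}, $W$ is nondecreasing in $B_{\lambda^k}(y)$ in the directions $e_i-a_ke_d$ and $b_ke_d-e_i$. So $-b_k\le\p_ig\le-a_k$ in $B_{c\lambda^k}(y')$. It follows that $\|g\|_{C^{1,\alpha}(\{|x'|\le1\})}\le C$ for some $\alpha>0$. We extend $g$ to $\R^{d-1}$ with a comparable norm.

\medskip
\emph{Step 2: barriers.} Decrease $\alpha$ so that $\alpha\le\alpha_1$ and $(1+\alpha)^2\sigma<\gamma_*$. Let $\varrho$ be a regularized distance \cite{Lie}. It is comparable to $x_d-g(x')$, it satisfies $|\nabla\varrho|\approx1$ and $[\nabla\varrho]_{C^\alpha}\le C$, and $|D^2\varrho|\le C\varrho^{\alpha-1}$ where $\varrho>0$. We normalize it so that $\varrho\le1$ in $B_1$. Let $\kappa=\alpha\sigma/2$ and $a\in\{\sigma,\sigma+\kappa\}$.

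Fix $x\in B_1$ with $t=\varrho(x)>0$, and let $\ell$ be the tangent affine function of $\varrho$ at $x$. Then
\[
|\varrho_+^a-\ell_+^a|(x+z)\le
\begin{cases}
Ct^{a+\alpha-2}|z|^2&\text{if }|z|\le ct,\\
C|z|^{a(1+\alpha)}&\text{otherwise},
\end{cases}
\]
and
\[
|\varrho_+^a(x+z)-\varrho_+^a(x)|\le C\min\{t^{a-1}|z|,|z|^a\}.
\]
Let $\xi$ be as in \eqref{eq:kernel}. The first bound gives $|L_\xi(\varrho_+^a-\ell_+^a)(x)|\le Ct^{a-2\sigma+2\kappa}$. The second one, together with \eqref{eq:kernel}, gives the same estimate for $(\LL-L_\xi)\varrho_+^a(x)$. We compute $L_\xi\ell_+^a$ from (S2), and conclude that the functions
\[
\overline b=\varrho_+^\sigma-\varrho_+^{\sigma+\kappa}+\chi,\qquad\underline b=\varrho_+^\sigma+\varrho_+^{\sigma+\kappa}-2\chi
\]
satisfy
\begin{equation}\label{eq:barrier}
\LL\overline b\ge c\varrho^{\kappa-\sigma}-C,\qquad\LL\underline b\le-c\varrho^{\kappa-\sigma}+C\qquad\text{in }B_1\cap\{0<\varrho<c\}.
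\end{equation}
Note that $\kappa<\sigma$, so these bounds blow up as $\varrho\to0$.

\medskip
\emph{Step 3: comparison.} Let $\delta_0$ be small, and let $v=\p_eW$ with $|e|=1$. Choose $A\ge1$ so that $A\overline b\ge1$ in $B_1\cap\{\varrho\ge\delta_0\}$. Suppose that $v-A\overline b$ has a positive maximum $m$ over $\overline B_1$. Since $|v|\le1$ in $B_1$, it is attained at some $x\in B_{3/4}$ with $0<\varrho(x)<\delta_0$. We test \eqref{eq:rhs} with $A\overline b+m$ in $B_1$. Outside $B_1$, both $v$ and $\overline b$ grow more slowly than $|x|^{2\sigma}$, with uniform bounds. So we obtain $A\,\LL\overline b(x)\le CA$. This contradicts \eqref{eq:barrier} if $\delta_0$ is small. Hence $|\nabla W|\le A\varrho_+^\sigma$ in $B_{1/2}$.

For the lower bound, (a) and (c) give $v_d\ge c_2\underline b$ in $B_1\cap\{\varrho\ge\delta_0\}$. Here $c_2>0$ does not depend on $\delta_0$, provided $\eps$ is small in terms of $\delta_0$. Also $v_d\ge0\ge\underline b$ in $B_1\setminus B_{3/4}$ and in $B_1\cap\{\varrho\le0\}$. At a negative minimum of $v_d-c_2\underline b$ we would obtain $c_2\LL\underline b(x)\ge-C$, with $0<\varrho(x)<\delta_0$. This again contradicts \eqref{eq:barrier} if $\delta_0$ is small. Hence $v_d\ge c_2\varrho_+^\sigma$ in $B_{1/2}$. \qed

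\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{t:main}]
We keep the normalization of Section \ref{s:stage3}. Fix $\gamma\in(\sigma,\gamma_*)$ and $x_0\in\p\Omega\cap B_1$. Let $A$ be so large that $N(x_0,r)=Ar^\gamma$ forces $r\le r_0$. This choice is independent of $x_0$. There are two possibilities.

The first is that $N(x_0,r)\le Ar^\gamma$ for all $r$. Then $w(x)\le A|x-x_0|^{1+\gamma}$ near $x_0$.

Otherwise, let $r_1\le r_0$ be the largest radius with $N(x_0,r_1)=Ar_1^\gamma$. Then $(x_0,r_1)$ is a $\gamma$-scale, and Proposition \ref{p:flat} applies. Integrating its gradient bounds along vertical lines, we see that $x_0$ satisfies (i). Moreover,
\[
N(x_0,r)\le CAr_1^\gamma(r/r_1)^\sigma\le CAr^\sigma\quad\text{for }r\le r_1,
\]
while $N(x_0,r)\le Ar^\gamma$ for $r\ge r_1$.

Thus, if (i) fails, the first possibility occurs for every $\gamma\in(\sigma,\gamma_*)$, and (ii) holds. The two alternatives exclude each other because $\sigma<\gamma_*$. In both cases $N(x_0,r)\le Cr^\sigma$ for all $r$, with $C$ independent of $x_0$. By Lemma \ref{l:holder}, $u\in C^{1,\sigma}(B_{1/2})$.
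\end{proof}

\section{Lipschitz continuity of weak solutions}\label{s:weak}

\begin{proposition}\label{p:lip}
Let $u$ be a weak solution of \eqref{eq:main} with $\|u\|_{L^\infty(B_2)}+\Tail(u)+\|\varphi\|_{C^{0,1}(B_2)}\le1$. Then $\Lip(u,B_1)\le C(d,s,p)$.
\end{proposition}

We approximate $u$ by solutions of double obstacle problems, which are Lipschitz for a soft reason. The next lemma holds for all $p\ge2$.

\begin{lemma}\label{l:double}
Let $\phi\le\Psi$ be compactly supported Lipschitz functions, and let $v$ be the minimizer of the $W^{s,p}(\R^d)$ seminorm under the constraint $\phi\le v\le\Psi$. Let $\psi\in W^{s,p}(\R^d)$ have compact support, with $0\le\psi\le(\Delta_hv-\Lambda|h|)_+$. If $\Delta_h\phi\le\Lambda|h|$ and $\Delta_h\Psi\le\Lambda|h|$ on $\supp\psi$, then
\[
\langle\A v(\cdot+h)-\A v,\psi\rangle\le0 .
\]
In particular, $\Lip v\le\max\{\Lip\phi,\Lip\Psi\}$.
\end{lemma}

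\begin{proof}
Where $\psi>0$, we have
\[
v+\psi\le v(\cdot+h)-\Lambda|h|\le\Psi,\qquad v(\cdot+h)-\psi\ge v+\Lambda|h|\ge\phi(\cdot+h).
\]
So both variations are allowed, and $\langle\A v,\psi\rangle\ge0\ge\langle\A v(\cdot+h),\psi\rangle$. For the last statement, take $\Lambda=\max\{\Lip\phi,\Lip\Psi\}$ and $\psi=(\Delta_hv-\Lambda|h|)_+$. The pairing is at least $c[\psi]_{W^{s,p}}^p$, so $\psi=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:lip}]
By mollifying, cutting off far away, and adding small constants in $B_{7/4}$, we find $u_k\in C_c^\infty(\R^d)$ with the following properties. They converge to $u$ in $L^{p-1}_{sp}$, in $W^{s,p}(B_{7/4})$ and uniformly in $B_{7/4}$, and $\varphi\le u_k\le2$ in $B_{7/4}$. Let $\theta_k=k\dist(x,B_{3/2}^c)$. In $B_{3/2}$ define
\[
\phi_k=\max\{\varphi,u_k-\theta_k\},\qquad\Psi_k=\min\{3,u_k+\theta_k\},
\]
and let $\phi_k=\Psi_k=u_k$ elsewhere. Let $v_k$ be the corresponding minimizer. It is Lipschitz by Lemma \ref{l:double}.

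\emph{Convergence.} The functions $\psi_k=v_k-u_k$ are uniformly bounded and supported in $\overline B_{3/2}$. Since $u_k$ is a competitor, $\langle\A v_k,\psi_k\rangle\le0$. The distribution $\A u$ is a nonnegative measure in $B_2$, carried by $\{u=\varphi\}$. On this set $\psi_k\ge-o(1)$. So $\langle\A u,\psi_k\rangle\ge-o(1)$, and
\[
c[\psi_k]_{W^{s,p}}^p\le\langle\A v_k-\A u_k,\psi_k\rangle\le\langle\A u-\A u_k,\psi_k\rangle+o(1)\le o(1)\big(1+[\psi_k]_{W^{s,p}}\big).
\]
Hence $v_k\to u$ in $L^p(B_{3/2})$.

\emph{Uniform estimate.} For large $k$, we have $\phi_k=\varphi$ and $\Psi_k=3$ in $B_{11/8}$. Write $v=v_k$. Let $T=T_0$, $F_0$ and $\delta$ be given by Lemma \ref{l:main} with $\theta=1/2$. Take a ball $B_{2Tr}(x_0)\subset B_{5/4}$ with $Tr\le1/8$, and let $M=\Lip(v,B_{2Tr}(x_0))$. Suppose that $Mr\ge C_1$, with $C_1$ large, and set $W=v(x_0+rx)/(rM)$.

We use Lemma \ref{l:double} with $\Lambda=1$, and \eqref{eq:split} with range $Tr$. Since $H$ is nondecreasing in $t$, the bracket in \eqref{eq:split} is at least $-Cr^{-1-sp}|h|$ wherever $\Delta_hv\ge0$. By (R1), the level $1/2$ is admissible for $W$ with error
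\[
Cr^{2\sigma-1-sp}M^{1-p}=C(Mr)^{1-p}\le F_0 .
\]
Also $\osc_{B_4}W\le6/(Mr)\le1$, so $\osc_{B_4}(W-e\cdot x)>\theta$ for every unit vector $e$. Lemma \ref{l:main} gives $|\nabla W|\le1-\delta$ in $B_{1/2}$. Whether or not $Mr\ge C_1$, we have shown that
\[
\Lip(v,B_{r/2}(x_0))\le(1-\delta)M+C_1/r .
\]
Consequently,
\[
\Lip(v,B_\rho)\le(1-\delta)\Lip(v,B_{\rho'})+\frac C{\rho'-\rho}\qquad\text{for }1\le\rho<\rho'\le\tfrac54 .
\]
These quantities are finite, so the standard iteration lemma \cite[Lemma 6.1]{Giu} gives $\Lip(v_k,B_1)\le C$. We let $k\to\infty$.
\end{proof}

\section{Sharpness}\label{s:sharp}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Let $U$ be the minimizer in Lemma \ref{l:double} in dimension one, with $\phi=(1-|t|)_+$ and $\Psi=(2-|t|)_+$. It is even, nonnegative and $1$-Lipschitz. Let
\[
Z=\{t\in[0,1]:U(t)=1-t\}.
\]

We first show that $Z\not\subset\{0\}$. Suppose otherwise, and let $\eta_\eps$ be a cutoff between $(-\eps,\eps)$ and $(-2\eps,2\eps)$. Subtracting a small multiple of $(1-\eta_\eps)U$ is an allowed variation. So
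\[
\langle\A U,U\rangle\le\langle\A U,\eta_\eps U\rangle\le C\int_\R\min\{|z|,1\}^{p-1}\min\{|z|,\eps\}\,|z|^{-1-sp}\dd z .
\]
The right-hand side tends to zero with $\eps$. This gives $U\equiv0$, which is impossible.

Next, $1\notin Z$. If $U(1)=0$, then $U$ is a weak supersolution near $t=1$, and hence a viscosity supersolution \cite{KKL}. The zero function touches it from below at $t=1$, and this forces $U\equiv0$ again. Since $U(t)+t$ is nondecreasing, we conclude that $Z=[0,a]$ with $0<a<1$.

Let $u(x)=U(x_1)$. Integrating out the other variables, we see that $u$ solves the obstacle problem near $x_0=ae_1$, with $\varphi=1-x_1$ and $\Omega=\{x_1>a\}$. A translation and a dilation bring it to the form \eqref{eq:main}. The function $V=1+\p_1u$ is nonnegative in $\R^d$. It equals $1$ for $x_1>2$, and it coincides with $\p_1(u-\varphi)$ near $x_0$.

\emph{The case $p<2/(1-s)$.} Since $u$ is bounded and Lipschitz in $\R^d$, it is a solution near $x_0$ with infinite range and error $0$. Normalize as in Section \ref{s:stage3}, and let $\LL$ be the operator with the full kernel $K_u$. The estimates \eqref{eq:kernel} and \eqref{eq:barrier} hold for it, with $\varrho=x_1$. The proof of Lemma \ref{l:visc} gives $\LL V=0$ in $\{x_1>0\}\cap B_3$. The function $V$ cannot vanish in this set, as we see by touching it from below with zero.

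Given $\delta_0$, choose $c_2>0$ so that $V\ge c_2\underline b$ in $B_1\cap\{x_1\ge\delta_0\}$. Suppose that $V-c_2\underline b$ has a negative minimum over $\overline B_1$, at a point $x$. Then $x\in B_{3/4}$ and $0<x_1<\delta_0$. Since $V\ge0$ outside $B_1$, the equation gives $0\le c_2(\LL\underline b(x)+C)$. For small $\delta_0$ this contradicts \eqref{eq:barrier}. Hence $V\ge c_2(x_1)_+^\sigma$ in $B_{1/2}$. So alternative (ii) of Theorem \ref{t:main} fails, and the point is regular.

\emph{The case $p\ge2/(1-s)$.} Now $p-1>sp$, so $\A U$ is an absolutely convergent integral and is continuous. It vanishes on an interval $[a,a+\eps]$. Suppose that $U$ is $C^{1,\alpha}$ near $a$. Then $V(a)=0$. Since $\sigma\le0$, dominated convergence allows us to take the right derivative of $\A U$ at $a$ under the integral. We obtain
\[
0=-(p-1)\int_\R\frac{|U(a)-U(y)|^{p-2}}{|a-y|^{1+sp}}\,V(y)\dd y .
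\]
The integrand is nonnegative, and it is positive for $y>2$. This is a contradiction.
\end{proof}

\end{document}
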